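# Packing strong subdigraphs and weighted dijoins in planar digraphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the arcs of every 68m-arc-strong planar directed multigraph can be partitioned into m strongly connected spanning subdigraphs. Consequently, every weighted planar digraph whose dicuts have weight at least τ packs ⌊τ/68⌋ dijoins. This settles the planar case of conjectures of Thomassen, of Bang-Jensen and Yeo, and of Shepherd and Vetta. With other constants, the results hold on every fixed surface, for K₅-minor-free digraphs, and for bounded treewidth.

## 1. Introduction

Digraphs are finite and may have parallel arcs and loops. Write d⁺(X) and d⁻(X) for the numbers of arcs leaving and entering a vertex set X, and d(X) for their sum. A digraph is *k-arc-strong* if d⁺(X) ≥ k for every nonempty proper vertex set X.

A *dicut* is the set of arcs leaving a nonempty proper vertex set that no arc enters. A *dijoin* is an arc set meeting every dicut. A digraph with nonnegative integer arc weights w *packs* m dijoins if it has m dijoins such that each arc e lies in at most w(e) of them.

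### The problems

**Conjecture A (Thomassen [19]).** For some k, every k-arc-strong digraph has an out-branching and an in-branching that are arc-disjoint.

**Conjecture B (Bang-Jensen and Yeo [6]).** For some k, every k-arc-strong digraph has two arc-disjoint strongly connected spanning subdigraphs.

**Conjecture C (Shepherd and Vetta [18], as stated in [8]).** A weighted digraph whose dicuts all have weight at least τ packs Ω(τ) dijoins.

Conjecture C relaxes the Edmonds–Giles conjecture, which asked for τ dijoins. Schrijver [16] refuted that conjecture with a planar example.

### Previous results

Conjecture B is known for semicomplete digraphs [6], locally semicomplete digraphs (Bang-Jensen and Huang), semicomplete compositions (Bang-Jensen, Gutin and Yeo), split digraphs (Bang-Jensen and Wang), and large, nearly complete digraphs (Zhou, Bang-Jensen and Gao). See [20] for the last result and an account of the others. Conjecture A also holds for independence number two [4].

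For Eulerian digraphs, Conjecture B can be deduced from the strong thin tree theorem announced in [15], using the circulation argument of [3]. That argument needs balanced cuts.

Towards Conjecture C, Shepherd and Vetta [18] found a half-integral packing of value τ/2. Cornuéjols, Liu and Ravi [8] packed ⌊τ/6⌋ dijoins when no arc has weight zero. Exact packings exist in the following cases:

- source–sink connected digraphs [10, 17];
- chordal digraphs [9];
- duals of planar digraphs with no K₅−e minor [11];
- τ = 2, when the arcs of positive weight form a connected subgraph [1, 2, 7].

For general weights, it is open whether any value of τ guarantees even two dijoins [9]. To my knowledge, this was also open for planar digraphs.

### New results

In a tree-decomposition, the *torso* of a bag is the graph it induces, with its intersection with each adjacent bag made into a clique. Call a digraph *(g,h)-decomposable* if its underlying graph has a tree-decomposition in which

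- adjacent bags share at most h vertices, and
- each torso has Euler genus at most g after at most h vertices are deleted.

Put

$$\gamma=\max\{17,\,9g\},\qquad K=4(\gamma+2h).$$

Planar digraphs have K = 68. Digraphs of Euler genus g ≥ 2 have K = 36g. By Wagner's structure theorem, K₅-minor-free digraphs are (0,3)-decomposable, so K = 92. Digraphs of treewidth t are (0,t)-decomposable.

**Theorem 1.** For every m ≥ 1, the arcs of a (g,h)-decomposable Km-arc-strong digraph can be partitioned into m strongly connected spanning subdigraphs.

The linear dependence on m is best possible. Taking m = 2 proves Conjectures A and B for these digraphs, with arbitrary prescribed roots in Conjecture A.

**Theorem 2.** A weighted (g,h)-decomposable digraph whose dicuts all have weight at least τ packs ⌊τ/K⌋ dijoins.

**Corollary 3.** If every directed cycle of a weighted planar digraph has weight at least τ, then the digraph packs ⌊τ/68⌋ feedback arc sets.

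The three conjectures remain open for unrestricted digraphs.

### Method

The starting point is an idea of Abdi, Dalirrooyfard and Neuwohner [1]. They remove a weight-zero vertex from a plane digraph and replace it by a gadget drawn inside the circle of its neighbours. The gadget is controlled by the crossing family of cuts that the removal endangers. We use this idea, though not their theorems, to remove *every* vertex in turn. This requires two additions.

First, a crossing-free gadget need not exist. We keep the unavoidable crossings as auxiliary vertices and use the family of tight cuts to restrict the faces they can form. Euler's formula then gives a vertex with a wide strip of parallel paths leaving it and another entering it.

Second, we show that a strip of width 4m can simulate any wider strip, as far as m colours are concerned. We may therefore widen a strip until the vertex has equal in-degree and out-degree, at which point it can be replaced by a gadget. No connectivity is lost in the induction.

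Planarity-preserving splitting in undirected graphs was studied by Nagamochi and Eades [14].

## 2. Networks and tight sets

Fix positive integers k and m. A *k-network* is a digraph G with a nonempty set T of *terminals* such that:

- every non-terminal has equal in-degree and out-degree;
- d⁺(X) ≥ k whenever X *splits* T, meaning that ∅ ≠ X∩T ≠ T.

A colouring of the arcs with m colours is *good* if, in each colour, every terminal can reach every other terminal. A network is *bad* if it has no good colouring. We regard a k-arc-strong digraph as a k-network in which all vertices are terminals.

Write V for the vertex set of G. A set X is *tight* if it splits T and min{d⁺(X), d⁻(X)} = k. Complements of tight sets are tight.

The difference d⁺(X) − d⁻(X) depends only on X∩T. Also

$$d(X)=2\min\{d^+(X),d^-(X)\}+|d^+(X)-d^-(X)|.$$

This gives the following fact.

**(T)** If X is tight and X′∩T = X∩T, then d(X′) ≥ d(X). Equality holds exactly when X′ is tight.

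**Lemma 4.** Let U and W be tight. For some W′ ∈ {W, V∖W}, the set U∩W′ is tight and no arc joins U∖W′ and W′∖U in either direction. Whether to take W or its complement can be decided from U∩T and W∩T alone.

*Proof.* For either choice of W′, let e be the number of arcs joining U∖W′ and W′∖U. Counting arcs gives

$$d^+(U)+d^+(W')=d^+(U\cap W')+d^+(U\cup W')+e,$$

and the same identity holds for d⁻.

Suppose first that all four regions determined by U and W contain terminals. Complementation negates d⁺ − d⁻. We can therefore choose W′ so that d⁺(U) = d⁺(W′) = k or d⁻(U) = d⁻(W′) = k. Both U∩W′ and U∪W′ split T. The corresponding identity shows that U∩W′ is tight and e = 0.

Otherwise, choose W′ so that one of U∩T and W′∩T contains the other. Then U∩W′ and U∪W′ meet T in these same two sets, in some order. Add the identities for d⁺ and d⁻ and apply (T). Again U∩W′ is tight and e = 0. ∎

A *pairing* at a non-terminal is a bijection between its entering and leaving arcs. Pairings at the vertices of a set S of non-terminals link the arcs of G into trails. To *split off* S, replace each trail whose ends lie outside S by a single arc, discard the closed trails contained in S, and delete S.

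This can be done one vertex at a time, in any order. It does not increase the number of arcs leaving any set. Hence:

**(S1)** A good colouring after splitting off gives a good colouring before it.

**(S2)** If splitting off S gives a k-network, then so does splitting off any subset of S with the same pairings.

Call a pairing at z *admissible* if splitting off z gives a k-network. The next lemma is a known form of Mader's splitting theorem [5, 12]. We include a proof.

**Lemma 5.** Every non-terminal z has an admissible pairing.

*Proof.* Pair each loop at z with itself and discard it. Replacing arcs az and zb by an arc ab lowers d⁺(X) by one if X separates z from both a and b. Otherwise it leaves d⁺(X) unchanged. So the result is a k-network unless some tight set contains z but neither a nor b. Say that such a set *blocks* the pair.

Fix an arc az, and suppose all pairs containing it are blocked. Let U be a minimal tight set containing z but not a. Given an arc zb, let W block the pair (az, zb).

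In Lemma 4 we cannot have W′ = V∖W, since az would then join W′∖U and U∖W′. So U∩W is tight. Minimality gives U ⊆ W, and hence b ∉ U.

Thus az and all arcs leaving z have their other ends outside U. These are more than half of the arcs at z, so d(U−z) < d(U), contrary to (T).

Some pair is therefore unblocked. Replace it by a single arc and repeat. ∎

## 3. Widening a strip

Let a and b be distinct terminals. A *strip of width w from a to b* consists of the following, for some r ≥ 0.

- There are w *tracks*: internally disjoint directed paths a, z(1,s), …, z(r,s), b, for s = 1, …, w. Their internal vertices are non-terminals.
- There are r *rows*. Row i is a directed path through z(i,1), …, z(i,w), in this order (*rightward*) or in the reverse order (*leftward*).

The arcs of the tracks and rows are *internal*. Each row also has an *entry arc* into its first vertex and an *exit arc* out of its last vertex. We require that the vertices z(i,s) have no other incidences. An exit arc may also be an entry arc. When r = 0, a strip is simply w parallel arcs.

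To *widen* a strip, insert any number of new tracks between its first two tracks, subdividing the rows accordingly. The result is a k-network, because it contains a subdivision of G and its new vertices are balanced.

**Lemma 6.** Suppose G contains a strip of width 4m from a to b. Let G′ be obtained by widening it, possibly by zero tracks. For every m-colouring of G′ there is an m-colouring of G such that, for each colour c:

1. a reaches b in colour c;
2. if one terminal reaches another in colour c in G′, then it does so in G.

*Proof.* Keep the colours of all non-internal arcs. Let α(i) and ω(i) be the colours of the entry and exit arcs of row i.

Along internal arcs of G′, the row number never decreases. It therefore suffices to colour the internal arcs of G so that colour c contains a path

- from a to b;
- from a to the last vertex of row j, whenever ω(j) = c;
- from the first vertex of row i to b, whenever α(i) = c;
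- from the first vertex of row i to the last vertex of row j, whenever i ≤ j and α(i) = ω(j) = c.

For c = 1, …, m, give colour c to tracks c and 3m+c. Call these tracks L(c) and R(c).

In a rightward row i, give colour α(i) to the part from track 1 to track m+1. Give colour ω(i) to the part from track 2m to track 4m.

In a leftward row i, give colour α(i) to the part from track 4m to track 3m. Give colour ω(i) to the part from track 2m+1 to track 1.

The first three kinds of path now exist. So does the fourth kind when rows i and j have opposite directions, by following L(c) or R(c).

We handle pairs of rightward rows using tracks m+1, …, 2m, which we call the *zone*. Pairs of leftward rows are handled symmetrically using tracks 2m+1, …, 3m. The two constructions use disjoint sets of arcs.

A *demand of colour c* is an interval [i,j], with i ≤ j, such that rows i and j are rightward and α(i) = ω(j) = c. Call it *minimal* if it contains no other demand of colour c.

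Two intersecting demands of one colour intersect in a demand of that colour. So the minimal demands of each colour are disjoint. It follows that each row starts at most one minimal demand and ends at most one. It also follows that at most m minimal demands span any gap between consecutive rows.

We route the minimal demands along arc-disjoint paths in the zone, with [i,j] routed from z(i,m+1) to z(j,2m). Process the rows in order. Between rows, the unfinished paths occupy distinct tracks. At a rightward row i, proceed as follows.

- If [i,i] is a demand, route it along the row. No other minimal demand starts or ends here.
- Otherwise, if a minimal demand ends here, let s be the track its path occupies. Finish that path along the row from track s to track 2m. If none ends but one starts, let s be an unoccupied track of the zone; one exists by the bound above.
- If a minimal demand [i,j] with j > i starts here, move each path on a track to the left of s one step to the right along the row. Start the new path on track m+1.

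All other unfinished paths stay on their tracks. The shifted paths use distinct row arcs to the left of s, and a finishing path uses only arcs to the right of s. So the paths are arc-disjoint. Give each one the colour of its demand.

Finally, any demand [i,j] of colour c contains a minimal one, say [i′,j′]. Follow row i to L(c), and follow L(c) to row i′. Continue along row i′, the path routed for [i′,j′], and row j′ as far as R(c). Then follow R(c) to row j, and row j to its end. This path has colour c. ∎

## 4. Removing an embedded piece

**Proposition 7.** Let D be a bad k-arc-strong digraph. Let Y and Z be disjoint vertex sets such that:

- D[Y] has Euler genus at most g;
- every vertex outside Y with a neighbour in Y belongs to Z;
- k ≥ 4m(γ + |Z|).

Then Y ≠ V(D), and some bad k-arc-strong digraph is obtained from D − Y by adding arcs with both ends in Z.

The proof occupies this section. We may assume that D has no loops. Put Q = V(D)∖Y. An *extension* is a k-network (G,T) with Q ⊆ T such that:

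- G[Q] is obtained from D[Q] by adding arcs within Z;
- every arc between Q and H := G − Q has an end in Z;
- every component of H has Euler genus at most g.

D itself is a bad extension. Let n be the minimum of |T∖Q| over all bad extensions.

If n = 0, then Q = T is nonempty. Splitting off all non-terminals by Lemma 5 proves the proposition, using (S1). We therefore assume n ≥ 1 and derive a contradiction.

### Step 1. Replacing vertices by gadgets

Take a bad extension with |T∖Q| = n and delete its loops. Suppose a non-terminal z has degree greater than four. Choose an admissible pairing at z.

Replace each pair that has an end in Q by a single arc. For the remaining pairs, take a small disc around z in an embedding of its component of H. Delete z and join the paired arcs by chords of the disc, with no three chords concurrent. Place a new non-terminal at each intersection of chords.

Splitting off the new vertices along the chords gives the admissible splitting of z. By (S2), the new digraph is a k-network, and so it is an extension.

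It is also bad. Given a good colouring of it, give each old arc at z the colour of the new arc containing it. Every monochromatic passage through the disc becomes a monochromatic passage through z, so the old network would have a good colouring.

No other old vertex changes degree. Repeating the operation gives a bad extension with |T∖Q| = n in which all non-terminals have degree at most four.

Among all such extensions, choose (G,T) with the fewest vertices plus arcs. It has no loops. By (S1):

**(M)** Splitting off a nonempty set of non-terminals of G never gives an extension.

For each component of H that has an arc, fix a cellular embedding in a surface of Euler genus at most g. Such embeddings exist; see [13].

### Step 2. Every non-terminal is a crossing on a tight cut

Let z be a non-terminal. If at most three arcs at z lie in H, then splitting off z changes H only by deletions and possibly the suppression of a vertex of degree two. An admissible pairing would then contradict (M). So z has four arcs, all in H.

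A pairing that pairs consecutive arcs around z preserves the embedding, so it is not admissible. If entering and leaving arcs alternated around z, both pairings would be of this kind, contrary to Lemma 5. The cyclic order is therefore

$$a_1z,\quad a_2z,\quad zb_1,\quad zb_2.$$

The only admissible pairing is the *straight* one, which pairs a₁z with zb₁ and a₂z with zb₂. From now on we call the non-terminals *crossings*.

The pair (a₁z, zb₂) is blocked, since otherwise Lemma 5 would complete it to an admissible pairing. Let W(z) be a tight set containing z but neither a₁ nor b₂. By (T), at most two arcs at z have their other ends outside W(z). Hence

$$z,a_2,b_1\in W(z),\qquad a_1,b_2\notin W(z),\qquad W(z)-z\text{ is tight}. \tag{1}$$

This configuration is the counterpart of the four-vertex obstruction to outer-planar gadgets in the introduction of [1].

### Step 3. Strands

The straight pairings link the arcs of G into trails, which we call *strands*. Each strand runs between terminals or is a closed trail of crossings.

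**Claim 1.** Splitting off any set of crossings straight gives a k-network. Every strand is a path between distinct terminals. Two strands with the same initial terminal, or the same final terminal, share no crossing.

*Proof.* Apply Lemma 5 repeatedly to split off all crossings. By (S2), each pairing used is admissible in G, so it is straight. The first assertion follows from (S2).

Let X be tight. By taking its complement if necessary, assume d⁺(X) = k. By the first assertion, at least k strands go from X∩T to T∖X. They use all the arcs leaving X, one each, and therefore they use no arc entering X. Every other strand never leaves X. Thus each strand crosses the boundary of a tight set at most once, and a closed strand never does.

By (1), one passage through a crossing z enters W(z) and the other leaves it. The passages therefore belong to different strands. One starts outside W(z) and ends inside, while the other starts inside and ends outside. Since G has no loops, the remaining assertions follow. ∎

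### Step 4. Faces

Let H₀ be a component of H containing a terminal. In Steps 4 and 5, assume that H₀ has an arc. By Claim 1, it has n₀ ≥ 2 terminals.

A *corner* is an angle between consecutive arcs of H₀ at a vertex. A corner at a crossing is *pure* if its arcs both enter or both leave the crossing, and *mixed* otherwise. Pure and mixed corners alternate around a crossing. By (1), W(z) separates the two neighbours at each pure corner of z.

For a face f, let t, p and q count its terminal, pure and mixed corners, respectively.

**Claim 2.** Every face satisfies t + q ≥ 2.

*Proof.* Suppose t + q ≤ 1. Let S be the set of vertices on f. Choose u ∈ S to be the vertex of the non-pure corner if there is one, and arbitrarily otherwise.

As there are no loops, f has at least two corners, so it has a pure corner. Some tight set therefore separates two vertices of S. This set or its complement meets S and avoids u.

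Among the tight sets that meet S and avoid u, choose U with |U∩S| minimum. Take z ∈ U∩S. Since z ≠ u, the vertex z is a crossing with a pure corner in f.

The tight sets W(z) and W(z) − z contain the same terminals. So the conclusion of Lemma 4 holds for U and one of

$$W'=W(z)-z,\qquad W'=V\setminus W(z).$$

In either case z ∉ W′, and W′ contains a neighbour x ∈ S of z at the pure corner.

The tight set U∩W′ avoids both u and z. By the choice of U, it is disjoint from S. Hence x ∉ U. But then the arc between z and x joins U∖W′ and W′∖U, contrary to Lemma 4. ∎

**Claim 3.** If t + q = 2, then p ≥ q. If t = 0, then p is even.

*Proof.* Suppose t = 0. As we walk around the face, its arcs change between forward and backward exactly at the pure corners. So p is even.

It remains to exclude (t,p,q) = (1,0,1) and (0,0,2). In both cases, the face is bounded by a directed cycle of length two.

In the first case, splitting off the crossing straight has the same effect as contracting this cycle into its terminal. In the second case, splitting off both crossings straight pulls two strands apart across the face. Both operations preserve embeddability and give k-networks by Claim 1. This contradicts (M). ∎

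Call a face *flat* if (t,p,q) is (2,0,0), (1,1,1) or (0,2,2). These are the *flat digons*, *flat triangles* and *flat quadrilaterals*.

Let H₀ have x crossings, e arcs and F faces, and let its surface have Euler genus g₀ ≤ g. There are 2e corners, of which 2x are pure and 2x are mixed. Euler's formula n₀ + x − e + F = 2 − g₀ gives

$$\sum_f(t+q-2)=\sum_f(t+p-2)=2(n_0-2+g_0). \tag{2}$$

### Step 5. A terminal with few broken corners

A *rung* is an arc between two crossings such that, on one side of it, the corner at one end is pure and the corner at the other end is mixed. The same then holds on its other side, because corner types alternate.

A flat triangle has exactly one rung, opposite its terminal corner. In a flat quadrilateral, the side opposite a rung is also a rung.

From each terminal corner we trace a *lane* of faces. If the face containing the corner is not a flat triangle, stop immediately. Otherwise, cross its rung. Whenever the lane enters a flat quadrilateral, leave through the opposite rung. Stop on entering any other kind of face.

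Each step is uniquely reversible. So a lane cannot cycle, and two lanes cannot enter a face through the same side of the same rung.

Call the starting corner *broken* if its lane stops in a non-flat face, and charge it to that face. A non-flat face receives at most t charges from its own corners and at most one through each rung on its boundary, counted with multiplicity. Each such rung uses one pure and one mixed corner, and each corner lies on two sides of the face. The total charge to the face is therefore at most t + 2 min{p,q}.

We claim that every non-flat face satisfies

$$t+2\min\{p,q\}\le 6(t+q-2)+3(t+p-2). \tag{3}$$

If t + q ≥ 3, the right side is at least 3t + 3p, which suffices. By Claims 2 and 3, the remaining cases are as follows.

| t | q | p | Left side | Right side |
|---|---|---|---|---|
| 2 | 0 | ≥ 1 | 2 | ≥ 3 |
| 1 | 1 | ≥ 2 | 3 | ≥ 3 |
| 0 | 2 | ≥ 4 | 4 | ≥ 6 |

This proves (3). Its right side is zero for flat faces. By (2), there are at most 18(n₀ − 2 + g) broken corners.

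If g ≤ 1, this number is less than 18n₀. If g ≥ 2, it is at most 9gn₀, since n₀ ≥ 2. So some terminal v of H₀ has at most γ broken corners.

If H₀ has no arc, let v be its only vertex.

### Step 6. Two strips at v

**Claim 4.** There is a strip of width 4m from v to another terminal, and a strip of width 4m from another terminal to v. Widening either strip gives an extension.

*Proof.* The broken corners divide the arcs of H at v into at most γ intervals. If there is no broken corner, cut the cyclic order anywhere. Group the arcs between v and Q according to their end in Z. Altogether, we have at most γ + |Z| groups.

Since G is bad, |T| ≥ 2. Hence d⁺(v) ≥ k ≥ 4m(γ + |Z|), and some group contains at least 4m arcs leaving v.

If this group consists of arcs between v and a single terminal, it contains a strip with no rows. Widening that strip only adds parallel arcs.

Otherwise, the group is an interval in H. Consider a corner between consecutive arcs of the interval. It is not broken. Its lane is therefore a flat digon, or a sequence consisting of a flat triangle, zero or more flat quadrilaterals, and a final flat triangle.

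If one of these lanes is a digon, then so are the adjacent lanes, since the shared arcs join terminals. All arcs of the interval would then join v to one terminal, a case already treated. So all the lanes are of the second kind.

The two sides of such a lane go straight through every crossing. They are therefore strands from v to a common terminal or the reverse, with equally many crossings. Corresponding crossings are joined by rungs. The first triangle has one pure and one mixed corner, so the two strands either both leave v or both enter v. Consequently, all arcs of our interval leave v.

Take 4m consecutive strands of the interval as tracks. By Claim 1, they are internally disjoint paths from v to a terminal other than v.

At the i-th crossing of an inner track, the two rungs are the two arcs not on that track. They are opposite, so one enters and one leaves. The i-th rungs thus form a directed path, which is row i. The remaining arc at each end of the row is its entry or exit arc. We have obtained a strip.

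New tracks can be drawn along the lane between the first two tracks. So widening preserves the embedding.

The same argument with arcs entering v gives the second strip. ∎

### Step 7. Removing v

Suppose d⁺(v) ≤ d⁻(v); the other case is symmetric. Widen the strip leaving v by d⁻(v) − d⁺(v) tracks, and call the result G′.

The vertex v is balanced in G′. Thus (G′, T − v) is an extension with only n − 1 terminals outside Q. By the choice of n, it has a good colouring.

Apply Lemma 6, with terminal set T. We obtain a colouring of G such that, in every colour, the vertices of T − v reach one another and v reaches T − v.

Apply Lemma 6 again, now to the strip entering v and with no widening. All reachability between terminals is preserved, and T − v now reaches v in every colour. The two strips may intersect, since the two applications are successive.

The resulting colouring of (G,T) is good. This contradiction proves Proposition 7. ∎

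## 5. Proofs of the main results

**Proof of Theorem 1.** Put k = Km = 4m(γ + 2h). Suppose there is a bad (g,h)-decomposable k-arc-strong digraph D. Choose D and its decomposition with as few bags as possible.

Let B be a leaf bag, and let S be its intersection with the adjacent bag. If B is the only bag, put S = ∅. Let A ⊆ B be a set of at most h vertices whose deletion leaves the torso with Euler genus at most g.

Apply Proposition 7 with Y = B∖(A∪S) and Z = A∪S. Then apply it to each vertex of A∖S in turn, taking Y to be that single vertex and Z to be the other remaining vertices of A∪S. In every application, |Z| ≤ 2h.

If B is the only bag, these applications remove every vertex, contrary to Proposition 7.

Otherwise, we obtain a bad k-arc-strong digraph from D − (B∖S) by adding arcs within S. The set S was already a clique in the adjacent torso. So deleting the bag B gives a valid decomposition of the new digraph with fewer bags, a contradiction. ∎

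**Proof of Theorem 2.** We use the reduction of Shepherd and Vetta [18]; see also [8]. Put m = ⌊τ/K⌋, and assume m ≥ 1.

Replace each arc uv of the given digraph D by τ copies of uv and w(uv) *reverse copies* vu. The resulting digraph is (g,h)-decomposable.

It is also τ-arc-strong. If an arc of D leaves a nonempty proper set X, then its τ copies leave X. Otherwise, the arcs of D entering X form a dicut, and at least τ reverse copies leave X.

By Theorem 1, the new digraph has m arc-disjoint strongly connected spanning subdigraphs. Let J(c) consist of the arcs of D that have a reverse copy in the c-th subdigraph.

Each subdigraph crosses every dicut of D backwards, which it can do only by a reverse copy. So each J(c) is a dijoin. An arc e lies in at most w(e) of these dijoins, because it has only w(e) reverse copies. ∎

**Proof of Corollary 3.** Treat each component separately and fix a plane embedding. Its directed cycles correspond to the minimal dicuts of the directed planar dual. Its feedback arc sets therefore correspond to the dijoins of the dual. Apply Theorem 2 with K = 68. ∎
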